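\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,a4wide,hyperref}

\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Aff{Aff}
\DeclareMathOperator\cd{cd}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\proj{Proj}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\vol{vol}
\newcommand{\af}{\mathbb{A}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\scrJ}{\mathcal{J}}
\newcommand{\scrN}{\mathcal{N}}
\newcommand{\scrS}{\mathcal{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
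\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Cohomological dimension of polynomial automorphism groups via semidegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the semidegrees on a polynomial ring in $n$ variables which are comparable to the usual degree form, up to scaling, a contractible metric space of dimension $n-1$. The full group $\Aut(\af^n)$ acts on this space with discrete orbits and algebraic stabilizers. This gives a substitute for the tree of Jung and van der Kulk in every dimension and characteristic. As applications we prove that a subgroup without non-trivial algebraic elements has cohomological dimension at most $n-1$, that over any finite field the rational cohomological dimension of $\Aut(\af^n)$ is exactly $n-1$, and that the Alperin--Shalen criterion for linear groups extends to groups of polynomial automorphisms.
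\end{abstract}

\section{Introduction}
\subsection{Summary}
A projective completion of an affine variety whose boundary is an irreducible ample divisor is described, after normalization at infinity, by a {\em semidegree}, i.e.\ a degree-like function which is additive on products. This correspondence was developed by Mondal \cite{Mon}, who also introduced the {\em linking number at infinity} to compare two semidegrees. In this article we use linking numbers as a distance, determine the homotopy type and the dimension of the resulting space of semidegrees, and let the automorphism group act on it.

For the affine plane there is a classical model. By the theorem of Jung and van der Kulk, $\Aut(\af^2)$ acts on a tree, and much of what is known about its subgroups comes from this action. For $n \geq 3$, to our knowledge, contractible spaces of this kind have been available only for groups of {\em tame} automorphisms in dimension three. We prove the following.

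\begin{enumerate}
\item For every $n$ the space of proper semidegrees on $\af^n$, taken up to scaling, is contractible and has dimension $n-1$. Contractibility and the upper bound for the dimension hold for a large class of affine varieties, including all flexible ones.
\item The cohomological dimension of a group of automorphisms exceeds that of its subgroups of bounded degree by at most $n-1$. The bound is attained over every finite field.
\item In characteristic zero, a finitely generated subgroup of $\Aut(\af^n)$ has finite virtual cohomological dimension iff its free abelian subgroups have bounded rank. We also show that every action of $\SL_m(\zz)$, $m \geq 3$, on $\af^n$ has bounded degree when $n \leq m(m-1)/2$.
\end{enumerate}

\subsection{Detailed Discussion of the Results}

\begin{notation}
$X$ is an irreducible affine variety of dimension $n \geq 1$ over an algebraically closed field $\kk$. We put $A := \kk[X]$ and $K := \kk(X)$. We fix a finite dimensional subspace $V \ni 1$ which generates $A$, and set $V_0 := \kk$, $V_d := V^d$ and $\deg f := \min\{d : f \in V_d\}$. On $\af^n$ we take the usual degree. For $g \in \Aut(X)$ let $g^*f := f \circ g$ and $\deg g := \max_{f \in V} \deg g^*f$. A subgroup of $\Aut(X)$ is {\em bounded} if its elements have bounded degree, or equivalently, if it lies in a linear algebraic group acting on $X$. An automorphism is {\em algebraic} if it generates a bounded subgroup.
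\end{notation}

\paragraph{The Space of Semidegrees:}
A {\em semidegree} is a function $\delta : A \setminus \{0\} \to \rr$ which vanishes on $\kk^*$ and satisfies
$$\delta(fg) = \delta(f) + \delta(g), \qquad \delta(f+g) \leq \max\{\delta(f), \delta(g)\},$$
where $\delta(0) := -\infty$. Unlike \cite{Mon} we allow real values. Thus $\delta$ extends to $K$, and $-\delta$ is a valuation. We call $\delta$ {\em proper} if $\delta \geq c\deg$ for some $c > 0$, and write $\scrN(X)$ for the set of proper semidegrees. It does not depend on $V$. It contains the projective semidegrees of \cite{Mon}, but we do not require finite generation. For $\delta, \delta' \in \scrN(X)$ the linking number at infinity and the distance are
$$l(\delta, \delta') := \sup_{f \in A \setminus \kk} \frac{\delta'(f)}{\delta(f)}, \qquad d(\delta, \delta') := \log\max\{l(\delta, \delta'),\ l(\delta', \delta)\}.$$
Put $F^\delta_t := \{f \in A : \delta(f) \leq t\}$ and $\vol(\delta) := \lim_{t \to \infty} n!\, t^{-n} \dim F^\delta_t$. Each proper semidegree has exactly one multiple in
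$$\scrS(X) := \{\delta \in \scrN(X) : \vol(\delta) = 1\}.$$
The group $\Aut(X)$ acts by $(g\delta)(f) := \delta(g^*f)$.

\begin{defn}
A {\em generic spray} on $X$ is a homomorphism of $\kk$-algebras
$$\sigma : A \to K[u_1, \ldots, u_r], \qquad \sigma(f) = \sum_\alpha \sigma_\alpha(f) u^\alpha,$$
such that $\sigma_0(f) = f$ for all $f$ and the induced map $A \otimes_\kk K \to K[u]$ is injective. In other words, it is a dominant morphism $\af^r_K \to X_K$ which sends the origin to the generic point of $X$.
\end{defn}

On $\af^n$ one takes $\sigma(f) := f(x+u)$. Flexible varieties and affine homogeneous spaces of semisimple groups also have generic sprays (Example \ref{spray-example}). The dimension of a metric space will always mean its covering dimension.

\begin{thm}[Main Theorem] \label{main}
\mbox{}
\begin{enumerate}
\item $\Aut(X)$ acts on $(\scrS(X), d)$ by isometries. The orbits are discrete and the stabilizers are linear algebraic groups.
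\item If $X$ has a generic spray, then $\scrS(X)$ is non-empty and contractible.
\item $\dim \scrS(X) \leq n-1$, with equality for $X = \af^n$.
\end{enumerate}
\end{thm}

\paragraph{Cohomological Dimension:}
We write $\cd_R$ for the cohomological dimension over a commutative ring $R$, and $\cd := \cd_\zz$.

\begin{thm} \label{cd-thm}
Assume that $X$ has a generic spray, e.g.\ $X = \af^n$. For every subgroup $\Gamma$ of $\Aut(X)$,
$$\cd_R \Gamma \leq n - 1 + \sup\{\cd_R H : H \text{ is a bounded subgroup of } \Gamma\}.$$
\end{thm}

\begin{cor} \label{rank-cor}
Let $X$ and $\Gamma$ be as above.
\begin{enumerate}
\item If the identity is the only algebraic element of $\Gamma$, then $\cd \Gamma \leq n-1$.
\item If $\Gamma$ is abelian, then its quotient by the subgroup of algebraic elements has rank at most $n-1$.
\end{enumerate}
\end{cor}

The second assertion resembles the bound of Dinh and Sibony \cite{DS} for commuting automorphisms of positive entropy of a compact K\"ahler manifold. Here, however, no assumption is made on the rate at which the degrees grow. Some hypothesis on $X$ is needed: the monomial automorphisms of $(\kk^*)^n$ contain a free abelian group of rank $\lfloor n^2/4 \rfloor$ with no non-trivial algebraic element.

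Over a finite field there are only finitely many automorphisms of each degree, so Theorem \ref{cd-thm} bounds the rational cohomological dimension of the whole group. The bound is exact.

\begin{thm} \label{finite-thm}
For every finite field $\ff_q$ and every $n \geq 1$,
$$\cd_\qq \Aut(\af^n_{\ff_q}) = n-1.$$
Every torsion-free subgroup of $\Aut(\af^n_{\overline\ff_q})$ has cohomological dimension at most $n-1$. In particular $\zz^n$ does not embed in this group.
\end{thm}

\paragraph{Finitely Generated Groups:}
Alperin and Shalen \cite{AS} characterized the finitely generated linear groups in characteristic zero which have finite virtual cohomological dimension. Their criterion, in the following form, holds without linearity.

\begin{thm} \label{as-thm}
Let $\Gamma$ be a finitely generated subgroup of $\Aut(\af^n)$.
\begin{enumerate}
\item In positive characteristic, $\cd_\qq \Gamma$ is finite.
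\item In characteristic zero, $\Gamma$ has finite virtual cohomological dimension iff the ranks of its free abelian subgroups are bounded.
\end{enumerate}
\end{thm}

Cantat and Xie \cite{CX} determined the actions of finite index subgroups of $\SL_m(\zz)$ on complex varieties of dimension at most $m-1$. For our varieties we obtain rigidity in a quadratic range of dimensions.

\begin{thm} \label{lattice-thm}
Let $m \geq 3$ and let $\Gamma$ have finite index in $\SL_m(\zz)$. If $X$ has a generic spray and $n \leq m(m-1)/2$, then every homomorphism $\Gamma \to \Aut(X)$ has bounded image.
\end{thm}

\paragraph{Earlier Work:}
For $X = \af^2$ our semidegrees lie in the valuative tree at infinity of Favre and Jonsson \cite{FJ}. The closest work in higher dimension is that of Lamy and Przytycki \cite{LP}; see also \cite{BFL}. They consider the weighted degrees in all tame systems of coordinates. These form a complex of dimension $n-1$, which they prove to be CAT(0) for $n = 3$ in characteristic zero. As they point out, the same construction for the full automorphism group gives a disconnected space when there are wild automorphisms. Theorem \ref{main} says that adding the remaining proper semidegrees makes the space contractible and does not raise its dimension. We make no claim about curvature or about a cell structure.

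Jonsson and Wu \cite{JW} study the distance $d$ and the volume on the much larger space of all filtrations comparable to the degree, in characteristic zero. Comparisons between uniform and volume-type distances, of which Lemma \ref{volume-gap} is an elementary instance, appear there and in \cite{BJ}. The idea of moving a valuation through a growing family of polydiscs goes back to Berkovich \cite[Chapter 6]{Ber}. Here we have to keep the homotopy among proper semidegrees and prove that it is continuous for $d$. The proof of Proposition \ref{approx} adapts the approximation by multiplier ideals due to Demailly and to Ein, Lazarsfeld and Smith \cite{ELS}.

\subsection{Organization}
Sections \ref{sec-volume}, \ref{sec-contract} and \ref{sec-dim} prove the three assertions of Theorem \ref{main}, in that order. Section \ref{sec-groups} contains the applications to groups.

\section{Linking Numbers and Volume} \label{sec-volume}
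In this section we collect the basic properties of $\scrN := \scrN(X)$ and prove assertion 1 of Theorem \ref{main}.

For a real function $\phi$ on $A \setminus \kk$ put $\|\phi\| := \sup_f |\phi(f)|/\deg f$. For $\delta \in \scrN$ the number $\|\delta\| = \max_V \delta$ is finite. If $\delta \geq c\deg$, then
$$\sup_{f \notin \kk} \left|\frac{\delta'(f)}{\delta(f)} - 1\right| \leq \frac{\|\delta - \delta'\|}{c}, \qquad \|\delta - \delta'\| \leq (e^{d(\delta, \delta')} - 1)\|\delta\|.$$
Hence $d(\delta, \delta')$ and $\|\delta - \delta'\|$ are metrics defining the same topology on $\scrN$. Moreover,
$$V_{\lfloor t/\|\delta\| \rfloor} \subseteq F^\delta_t \subseteq V_{\lfloor t/c \rfloor} \qquad (t \geq 0).$$
So the spaces $F^\delta_m$, $m = 0, 1, 2, \ldots$, form a graded linear series on the projective closure of $X$, and they define birational maps for $m \gg 0$. The volume theorem and the Fujita approximation theorem for such series give the following. (Dimensions do not change if $\kk$ is enlarged to an uncountable field.)

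\begin{thm}[{\cite[Theorems 2.13 and 3.5]{LM}}, see also \cite{KK}] \label{fujita}
For $\delta \in \scrN$ the limit $\vol(\delta)$ exists and lies in $(0, \infty)$. For every $\epsilon > 0$ there is $m$ such that
$$\lim_{j \to \infty} \frac{n! \dim (F^\delta_m)^j}{(mj)^n} \geq \vol(\delta) - \epsilon.$$
\end{thm}

The volume reverses order, and $\vol(\lambda\delta) = \lambda^{-n}\vol(\delta)$. Therefore $\log\vol$ is $n$-Lipschitz for $d$, and $\delta \mapsto \vol(\delta)^{1/n}\delta$ is a continuous retraction of $\scrN$ onto $\scrS(X)$. In the other direction, the volume controls the linking number of two comparable semidegrees.

\begin{lemma} \label{volume-gap}
If $\delta \leq \delta'$ in $\scrN$, then
$$\left(1 - \frac{1}{l(\delta, \delta')}\right)^n \leq 1 - \frac{\vol(\delta')}{\vol(\delta)}.$$
\end{lemma}

\begin{proof}
Let $f \in A$ satisfy $a := \delta(f) < b := \delta'(f)$, and put $t := jb - 1$ for a large integer $j$. Both $F^{\delta'}_t$ and $f^j F^\delta_{t - ja}$ are subspaces of $F^\delta_t$. They intersect trivially, since $\delta' \geq jb$ on the non-zero multiples of $f^j$. Hence
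$$\dim F^\delta_t \geq \dim F^{\delta'}_t + \dim F^\delta_{t - ja}.$$
Letting $j \to \infty$ gives $\vol(\delta) \geq \vol(\delta') + (1 - a/b)^n\vol(\delta)$. Now take the supremum over $f$.
\end{proof}

\begin{prop} \label{discrete}
$\Aut(X)$ acts on $\scrN$, preserving $d$ and $\vol$. The stabilizer of each $\delta \in \scrN$ is a linear algebraic group acting on $X$, and there is $\epsilon_\delta > 0$ such that $d(g\delta, \delta) < \epsilon_\delta$ implies $g\delta = \delta$.
\end{prop}

\begin{proof}
Since $\deg f \leq \deg(g^{-1})\deg(g^*f)$, the semidegree $g\delta$ is proper. The invariance of $d$ and $\vol$ is clear.

Let $t_0 := \|\delta\|$, so that $W := F^\delta_{t_0}$ generates $A$. The automorphisms preserving $W$ form the closed subgroup of $\GL(W)$ which preserves the ideal of relations, and this group acts rationally on $A$. For $T \geq t_0$ it has the closed subgroup
$$H_T := \{g : g^*F^\delta_t = F^\delta_t \text{ for all } t \leq T\}.$$
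These subgroups decrease, and their intersection is the stabilizer of $\delta$. By Noetherianity the stabilizer equals $H_T$ for some $T$.

Elements with distinct values of $\delta$ are linearly independent, so $\delta$ takes only finitely many values in $(0, 2T]$ on $A$. Choose $\epsilon_\delta \in (0, \log 2)$ smaller than all the gaps between their logarithms. If $d(g\delta, \delta) < \epsilon_\delta$, then $\delta(g^*f) = \delta(f)$ whenever $\delta(f) \leq T$. Thus $g \in H_T$.
\end{proof}

\section{Contractibility} \label{sec-contract}
In this section we prove assertion 2 of Theorem \ref{main}. We start with the supply of generic sprays.

\begin{example} \label{spray-example}
Assume that the group generated by all actions of the additive group on $X$ has an open orbit $O$. This holds for the flexible varieties of \cite{AFKKZ} and for affine homogeneous spaces of semisimple groups. Given additive actions $\phi^1, \ldots, \phi^r$, let $Z \subseteq X \times X$ be the closure of the image of
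$$X \times \af^r \ni (x, u) \mapsto (x,\ \phi^r_{u_r} \circ \cdots \circ \phi^1_{u_1}(x)).$$
It is irreducible and contains the diagonal. If the actions are chosen so that $\dim Z$ is maximal, then $Z$ is stable under every additive action on the second factor. Hence $Z \supseteq O \times O$, and the map is dominant. Pulling back functions from the second factor gives a generic spray.
\end{example}

For the rest of this section we fix a generic spray $\sigma$.

\begin{lemma} \label{spray-degree}
The semidegree $\delta_\sigma(f) := \deg_u \sigma(f)$ is proper.
\end{lemma}

\begin{proof}
For the standard spray on $\af^n$ we have $\delta_\sigma = \deg$. In general, regard $A_K := A \otimes K$ as a subring of $K[u]$. Let $B := \bigoplus_d (V_d \otimes K)t^d$, let $Y$ be the normalization of $\proj B$, and let $D$ be the divisor of $t$ on $Y$. For each component $E$ of $D$, extend $\ord_E$ to a real valuation of $K(u)$. These valuations are trivial on $K$, so there is a positive integer $C$ such that $\ord_E(f) \geq -C\deg_u f$ for all $E$ and all non-zero $f \in A_K$. Thus $f \in H^0(Y, mD)$ for $m := C\deg_u f$.

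The section ring of $D$ is a finite $B$-module. Hence its submodule $\bigoplus_m (A_K \cap H^0(Y, mD))t^m$ has finitely many homogeneous generators, and there is $e$ with $A_K \cap H^0(Y, mD) \subseteq V_{m+e} \otimes K$ for all $m$. It follows that $\deg f \leq C\delta_\sigma(f) + e$ for $f \in A \setminus \{0\}$. Finally, the injectivity of $A_K \to K[u]$ gives $\delta_\sigma(f) \geq 1$ for $f \notin \kk$. So $\deg \leq (C + e)\delta_\sigma$.
\end{proof}

\begin{proof}[Proof of assertion 2 of Theorem \ref{main}]
For $\delta \in \scrN$, $s \in [0,1]$ and $t \in \rr$ define
$$H(\delta, s, t)(f) := \max\{s\,\delta(\sigma_\alpha(f)) + t|\alpha| : \sigma_\alpha(f) \neq 0\}.$$
This is the composition of $\sigma$ with a Gauss extension of $s\delta$ to $K[u]$, so it is a semidegree.

Choose an integer $C$ and a non-zero $h \in V_C$ such that the polynomials in $h\sigma(V)$ have degree at most $C$ and coefficients in $V_C$. If $f \in V_d$ and $\sigma_\alpha(f) \neq 0$, then $\sigma_\alpha(f) \in h^{-d}V_{Cd}$. Since $0 \leq \delta \leq \|\delta\|\deg$ on $A \setminus \{0\}$, we obtain
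\begin{gather}
|\alpha| \leq Cd, \qquad |\delta(\sigma_\alpha(f))| \leq C\|\delta\|d, \label{height}\\
\|H(\delta, s, t) - H(\delta', s', t')\| \leq 2C\|s\delta - s'\delta'\| + C|t - t'|. \label{lipschitz}
\end{gather}
Write $\delta_t := H(\delta, 1, t)$. The term $\alpha = 0$ shows that $\delta_t \geq \delta$, so $\delta_t \in \scrN$.

\begin{claim*}
With $\delta_{-\infty} := \delta$, the map $(\delta, t) \mapsto \delta_t$ is continuous on $\scrN \times [-\infty, \infty)$.
\end{claim*}

By \eqref{lipschitz} we have $\|\delta'_t - \delta\| \leq 2C\|\delta' - \delta\| + \|\delta_t - \delta\|$. So it suffices to show that $\delta_t \to \delta$ as $t \to -\infty$, for fixed $\delta$. By \eqref{height}, $\delta_t = \delta$ on $V_d$ as soon as $t \leq -C\|\delta\|d$. Thus for each $m$ and all sufficiently negative $t$,
$$(F^\delta_m)^j \subseteq F^{\delta_t}_{mj} \quad \text{for all } j.$$
Theorem \ref{fujita} implies that $\vol(\delta_t) \to \vol(\delta)$. By Lemma \ref{volume-gap}, $d(\delta, \delta_t) = \log l(\delta, \delta_t) \to 0$. This proves the claim.

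By Lemma \ref{spray-degree} there is $c > 0$ with $\delta_\sigma \geq c\deg$. Put $T(\delta) := (C\|\delta\| + 1)/c$, a continuous function of $\delta$. Looking at a term with $|\alpha| = \delta_\sigma(f)$ and using \eqref{height}, we find
$$H(\delta, s, T(\delta)) \geq T(\delta)\delta_\sigma - C\|\delta\|\deg \geq \deg \qquad (0 \leq s \leq 1).$$
So these semidegrees are proper. First follow $\delta_{T(\delta) + \log r}$ as $r$ goes from $0$ to $1$. Then follow $H(\delta, s, T(\delta))$ as $s$ goes from $1$ to $0$. This is a homotopy in $\scrN$ from the identity to the map $\delta \mapsto T(\delta)\delta_\sigma$. Composed with the retraction onto $\scrS(X)$, it contracts $\scrS(X)$ to the multiple of $\delta_\sigma$ of volume one.
\end{proof}

\section{Dimension} \label{sec-dim}
The goal of this section is assertion 3 of Theorem \ref{main}. The bound comes from Abhyankar's inequality: the values of a semidegree span a $\qq$-vector space of dimension at most $n$. To use it we have to control the metric, which involves functions of all degrees, by functions of bounded degree.

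We need the following standard facts about metric spaces \cite[Chapters 1 and 4]{Eng}.
\begin{enumerate}
\item[(D1)] Dimension does not increase on passing to a subspace. A space has dimension $\leq r$ if it does so locally, or if it is a countable union of closed sets of dimension $\leq r$.
\item[(D2)] A space has dimension $\leq r$ iff it is a union of $r+1$ subspaces of dimension $\leq 0$. A space with a $\sigma$-locally finite base of open and closed sets has dimension $\leq 0$.
\item[(D3)] If $\dim Z \leq r$, then every open cover of $Z$ has a locally finite open refinement of multiplicity $\leq r+1$, and every continuous map from a closed subset of $Z$ to the $r$-sphere extends to $Z$.
\item[(D4)] The limit of an inverse sequence of separable metric spaces of dimension $\leq r$ has dimension $\leq r$.
\end{enumerate}

We say that a continuous map $\tau : Z \to T$ of metric spaces is {\em splitting} if, for every $\epsilon > 0$, each point of $\tau(Z)$ has an open neighbourhood whose preimage is a disjoint union of open sets of diameter $\leq \epsilon$. The next lemma is a variant of Kat\v{e}tov's theorem on uniformly zero-dimensional maps.

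\begin{lemma} \label{splitting}
If $\tau : Z \to T$ is splitting, then $\dim Z \leq \dim T$.
\end{lemma}

\begin{proof}
By (D1) and (D2) we may assume that $\tau$ is onto and $\dim T = 0$. For each $\epsilon = 1/j$, refine the given neighbourhoods to a partition of $T$ into open sets. This yields a partition of $Z$ into open sets of diameter $\leq 1/j$. Together these partitions form a base as in (D2).
\end{proof}

\subsection{The affine space}
In this subsection $A = \kk[x_1, \ldots, x_n]$. We write $f(x+u) = \sum \partial_\alpha(f)u^\alpha$, so that the $\partial_\alpha$ are the Hasse derivatives and $\delta_t(f) = \max_\alpha(\delta(\partial_\alpha f) + t|\alpha|)$. Put $\scrN^1 := \{\delta \in \scrN : \delta(x_1) = 1\}$. For each integer $C \geq 1$ we have the closed subset
$$\scrN_C := \{\delta \in \scrN^1 : \|\delta\| \leq C, \text{ and } \delta(\partial_\alpha f) \leq \delta(f) + C|\alpha| \text{ for all } f, \alpha\}.$$

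\begin{prop} \label{approx}
For each $C$ there is $C'$ with the following property. If $m \geq 1$ and $\delta, \delta' \in \scrN_C$ satisfy $|\delta - \delta'| \leq 1$ on $V_m \setminus \{0\}$, then $\|\delta - \delta'\| \leq C'/m$.
\end{prop}

\begin{proof}
Let $p$ be the characteristic of $\kk$ if it is positive, and let $p := 2$ otherwise.

\begin{claim*}
Let $f$ have degree $D > 0$ and let $q$ be a power of $p$. There are finitely many non-zero polynomials $g_i$ of degree $\leq D/q$ such that
$$\left|\max_i \delta(g_i) - \delta(f)/q\right| \leq (2n+1)C \quad \text{for all } \delta \in \scrN_C.$$
\end{claim*}

The claim implies the proposition. Indeed, replacing a non-constant $f$ by a power we may assume that $D > m$. Take the least $q$ with $D/q \leq m$. Then $q < pD/m$, and
$$|\delta(f) - \delta'(f)| \leq q\,((4n+2)C + 1) \leq p\,((4n+2)C + 1)\,D/m.$$
It remains to prove the claim.

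\paragraph{Case 1: positive characteristic.}
Write $f = \sum_\alpha x^\alpha g_\alpha^q$, where $\alpha$ runs over $I := \{0, \ldots, q-1\}^n$. We take the non-zero $g_\alpha$. They have degree $\leq D/q$, and $\delta(f) \leq nCq + q\max\delta(g_\alpha)$.

The operator $x^\beta\partial_\beta$ multiplies $x^\gamma$ by $\binom{\gamma}{\beta}$. For $\beta \in I$ this coefficient depends only on $\gamma$ modulo $q$, by Lucas' theorem. The matrix $\left(\binom{\gamma}{\beta}\right)_{\gamma, \beta \in I}$ is unitriangular. Hence each projection $f \mapsto x^\alpha g_\alpha^q$ is a $\kk$-linear combination of the operators $x^\beta\partial_\beta$, $\beta \in I$. It follows that
$$q\,\delta(g_\alpha) \leq \delta(x^\alpha g_\alpha^q) \leq \delta(f) + 2nCq,$$
as required.

\paragraph{Case 2: characteristic zero.}
Let $Z \subseteq \pp^n$ be the divisor of degree $D$ defined by $f$. Let $\scrJ$ be the multiplier ideal of $Z/q$, and put $e := \lfloor D/q \rfloor$. By Nadel vanishing and Mumford's regularity theorem, $\scrJ(e)$ is globally generated \cite[Proposition 9.4.26]{Laz}. We take for the $g_i$ a basis of its global sections, viewed as polynomials of degree $\leq e$.

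Let $\delta \in \scrN_C$ and $\nu := -\delta$. Choose $j$ with $M := \delta(x_j)$ maximal; then $0 < M \leq C$. The centre of $\nu$ lies in the chart of $\pp^n$ with coordinates $z_j := 1/x_j$ and $z_i := x_i/x_j$ for $i \neq j$. Evaluating $\nu$ on local generators gives
\begin{align}
\nu(Z) = DM - \delta(f), \qquad \nu(\scrJ) = eM - \max_i \delta(g_i). \label{local-values}
\end{align}
Subadditivity \cite[Theorem 9.5.20]{Laz} gives $\mathcal{O}(-Z) \subseteq \scrJ^q$, so that $\nu(\scrJ) \leq \nu(Z)/q$.

For a lower bound take a log resolution $\pi : Y \to \pp^n$ of $Z$. At a general closed point of the centre of $\nu$ on $Y$, choose local parameters $y_1, \ldots, y_n$ such that $\pi^*Z$ is supported on $y_1 \cdots y_n = 0$. The Jacobian $J := \det(\partial z/\partial y)$ is a local equation of $K_{Y/\pp^n}$. If $\gamma$ is a local section of $\scrJ$, then $\operatorname{div}(\gamma J) \geq \lfloor \pi^*Z/q \rfloor$ by the definition of $\scrJ$. Hence $\operatorname{div}(\gamma J y_1 \cdots y_n) \geq \pi^*Z/q$, and
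$$\nu(\scrJ) \geq \nu(Z)/q - \nu(Jy_1 \cdots y_n).$$
By the chain rule,
$$\frac{1}{Jy_1 \cdots y_n} = \pm x_j^{n+1}\det\left(\frac{1}{y_a}\frac{\partial y_a}{\partial x_b}\right).$$
Each entry of this matrix is a difference of logarithmic derivatives of polynomials, so its $\delta$-value is at most $C$. Therefore $\nu(Jy_1 \cdots y_n) \leq (2n+1)C$. Now \eqref{local-values} shows that
$$\max_i \delta(g_i) - \delta(f)/q = (e - D/q)M + (\nu(Z)/q - \nu(\scrJ))$$
lies in $[-C, (2n+1)C]$. This completes the proof.
\end{proof}

\begin{lemma} \label{dim-NC}
$\dim \scrN_C \leq n-1$.
\end{lemma}

\begin{proof}
For $m \geq 1$ and $1 \leq j \leq \dim V_m$ put
$$\mu_{m,j}(\delta) := \min\{t : \dim(F^\delta_t \cap V_m) \geq j\}.$$
For fixed $m$ these are the values of $\delta$ on $V_m \setminus \{0\}$. They satisfy $|\mu_{m,j}(\delta) - \mu_{m,j}(\delta')| \leq m\|\delta - \delta'\|$. Listing all the $\mu_{m,j}$ in a sequence, we get a continuous map $\tau : \scrN_C \to \rr^{\mathbb N}$.

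Let $T_N \subseteq \rr^N$ be the union of all affine subspaces of dimension $\leq n-1$ defined over $\qq$. Then $\dim T_N \leq n-1$ by (D1). The values of $\delta \in \scrN_C$ include $1$ and span a $\qq$-vector space of dimension $\leq n$. So the first $N$ coordinates of $\tau(\delta)$ form a point of $T_N$. By (D4) the image of $\tau$ has dimension $\leq n-1$. It suffices to show that $\tau$ is splitting.

Fix $\delta_0 \in \scrN_C$ and $\epsilon > 0$. Take $m \geq C'/\epsilon$, and let $\Lambda$ be the finite set of values of $\delta_0$ on $V_m \setminus \{0\}$. Choose $\eta \in (0, 1/2)$ such that distinct elements of $\Lambda$ differ by more than $3\eta$. The conditions $|\mu_{m,j}(\delta) - \mu_{m,j}(\delta_0)| < \eta$, for all $j$, define the preimage $U$ of a neighbourhood of $\tau(\delta_0)$.

For $\delta \in U$ and $f \in V_m \setminus \{0\}$, there is a unique $r_\delta(f) \in \Lambda$ within $\eta$ of $\delta(f)$. If $\delta, \delta' \in U$ and $\|\delta - \delta'\| < \eta/m$, then $r_\delta = r_{\delta'}$. So the level sets of $\delta \mapsto r_\delta$ partition $U$ into open sets. Two points of one level set differ by less than $1$ on $V_m \setminus \{0\}$. By Proposition \ref{approx} each level set has diameter $\leq \epsilon$.
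\end{proof}

\begin{prop} \label{dim-affine}
$\dim \scrN^1 \leq n-1$.
\end{prop}

\begin{proof}
The union $\scrN^+ := \bigcup_C \scrN_C$ has dimension $\leq n-1$ by (D1). If $\delta \in \scrN^1$ and $t < 0$, then $\delta_t \in \scrN^+$. Indeed, $\delta_t(x_i) = \delta(x_i)$, and since $\partial_\alpha\partial_\beta$ is a scalar multiple of $\partial_{\alpha+\beta}$, we have $\delta_t(\partial_\beta f) \leq \delta_t(f) + |t||\beta|$.

Let $\mathcal U$ be a finite open cover of $\scrN^1$. Using the metric $\|\delta - \delta'\|$, put
$$\lambda(\delta) := \min\{1,\ \max_{U \in \mathcal U}\operatorname{dist}(\delta, \scrN^1 \setminus U)\}.$$
This function is positive and $1$-Lipschitz, and each open ball $B(\gamma, \lambda(\gamma))$ lies in a member of $\mathcal U$. By the claim in Section \ref{sec-contract}, every point has a neighbourhood on which $\|\delta_t - \delta\| < \lambda(\delta)/4$ for some fixed $t < 0$. This inequality persists when $t$ decreases. A partition of unity therefore gives a continuous function $t(\delta) < 0$ such that $\psi(\delta) := \delta_{t(\delta)}$ satisfies $\|\psi(\delta) - \delta\| < \lambda(\delta)/4$ everywhere.

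Cover $\scrN^+$ by the balls $B(\gamma, \lambda(\gamma)/4)$, refine to an open cover of multiplicity $\leq n$, and pull it back by the continuous map $\psi : \scrN^1 \to \scrN^+$. If $\psi(\delta) \in B(\gamma, \lambda(\gamma)/4)$, then
$$4\|\delta - \gamma\| < \lambda(\delta) + \lambda(\gamma) \leq 2\lambda(\gamma) + \|\delta - \gamma\|,$$
so $\delta \in B(\gamma, \lambda(\gamma))$. Thus the pulled back cover refines $\mathcal U$, and it has multiplicity $\leq n$.
\end{proof}

\subsection{The general case}
Now let $X$ be arbitrary, and choose a Noether normalization $P := \kk[x_1, \ldots, x_n] \subseteq A$.

\begin{lemma} \label{restriction}
Restriction to $P$ is a splitting map $\scrN(X) \to \scrN(\af^n)$.
\end{lemma}

\begin{proof}
The usual degree on $P$ extends to a semidegree on $A$, which is bounded above by a multiple of the degree on $A$. Hence the restriction of a proper semidegree is proper. Restriction does not increase $d$, so it is continuous.

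Fix $\gamma \in \scrN(\af^n)$, and let $\gamma_1, \ldots, \gamma_r$ be its extensions to $K$. By weak approximation there are $a \in K^*$ and $\kappa > 0$ such that $|\gamma_i(a) - \gamma_j(a)| \geq \kappa$ for $i \neq j$. For $b \in K^*$, the numbers $\gamma_i(b)$ are the slopes of the Newton polygon, with respect to $\gamma$, of the characteristic polynomial of $b$ over $\kk(x)$. Suppose that $b$ is a sum of products of at most $e$ elements of $V \cup \{a\}$. Writing multiplication by these elements in a fixed basis of $K$ over $\kk(x)$, we see that the coefficients of this polynomial are quotients of polynomials of degree $O(e)$. Consequently there is a constant $C$, depending only on $\gamma$ and $a$, such that for every $\delta \in \scrN(X)$, with $\eta := \|\delta|_P - \gamma\|$,
\begin{align}
|\gamma_i(b)| \leq Ce \ \text{ for all } i, \qquad |\delta(b) - \gamma_i(b)| \leq C\eta e \ \text{ for some } i. \label{newton}
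\end{align}

Assume that $\eta < \min\{1, \kappa/(4C)\}$. There is a unique index $i$ with $|\delta(a) - \gamma_i(a)| \leq C\eta$, and it is a locally constant function of $\delta$. Fix a positive integer $L$ with $3\kappa L/4 - 3C > \kappa(L+1)/4$. Given $f \in A$ of degree $d \geq 1$, let $b := fa^{Ld}$ and $e := (L+1)d$. By \eqref{newton} we have $|\delta(f) - \gamma_j(f)| \leq 3Cd$ for all $j$. Hence, for $j \neq i$,
$$|\delta(b) - \gamma_j(b)| \geq 3\kappa Ld/4 - 3Cd > C\eta e.$$
So the second inequality of \eqref{newton} holds for $b$ with the same index $i$ as for $a$. Subtracting, we get $\|\delta - \gamma_i\| \leq C(2L+1)\eta$. Thus the index $i$ partitions the preimage of a small ball around $\gamma$ into open sets of small diameter.
\end{proof}

\begin{proof}[Proof of assertion 3 of Theorem \ref{main}]
Rescaling is a homeomorphism from $\scrS(X)$ onto $\{\delta \in \scrN(X) : \delta(x_1) = 1\}$. The latter space has dimension $\leq n-1$ by Lemmas \ref{splitting} and \ref{restriction} and Proposition \ref{dim-affine}.

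On $\af^n$ let $\deg_w$ be the weighted degree with positive weights $w_1, \ldots, w_n$. Then
$$\vol(\deg_w) = (w_1 \cdots w_n)^{-1}, \qquad d(\deg_w, \deg_{w'}) = \max_i|\log w_i - \log w'_i|.$$
So the weighted degrees of volume one form a copy of $\rr^{n-1}$ in $\scrS(\af^n)$.
\end{proof}

\section{Automorphism Groups} \label{sec-groups}
Throughout this section $X$ has a generic spray and $\scrS := \scrS(X)$. We first map $\scrS$ equivariantly to a simplicial complex, which gives the upper bounds. We then construct cycles of top dimension over finite fields, and end with the results on finitely generated groups.

\subsection{The upper bound}

\begin{lemma} \label{nerve}
Let $\Gamma$ be a subgroup of $\Aut(X)$.
\begin{enumerate}
\item $\scrS/\Gamma$ is a metric space of dimension $\leq n-1$.
\item There is a continuous equivariant map from $\scrS$ to a simplicial $\Gamma$-complex $\Sigma$ of dimension $\leq n-1$, in which the stabilizer of each simplex is bounded and fixes that simplex pointwise.
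\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{discrete} each orbit is uniformly discrete, hence closed. So the distance between orbits is a metric. Let $\pi : \scrS \to \scrS/\Gamma$ be the projection. For $j \geq 1$ let $\scrS_j$ be the set of $\delta$ such that every $g \in \Gamma$ either fixes $\delta$ or moves it by at least $1/j$. These sets are closed and invariant, and they cover $\scrS$.

Suppose that $\delta, \delta' \in \scrS_j$ and $d(\delta, g\delta') < d(\delta, \delta') < 1/(2j)$. Then $d(\delta', g\delta') < 1/j$, so $g\delta' = \delta'$, which is absurd. Thus $\pi$ maps small balls of $\scrS_j$ isometrically onto balls of the closed set $\pi(\scrS_j)$. Assertion 1 follows from (D1).

The translates of the ball $B_\delta := B(\delta, \epsilon_\delta/2)$ by different cosets of the stabilizer $\Gamma_\delta$ are disjoint. By (D3) there is a locally finite open cover $\{W_i\}$ of $\scrS/\Gamma$ of multiplicity $\leq n$, with $W_i \subseteq \pi(B_{\delta_i})$ for suitable $\delta_i$. The set $\pi^{-1}(W_i)$ is the disjoint union of the open sets
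$$W_{i,g} := gB_{\delta_i} \cap \pi^{-1}(W_i), \qquad g \in \Gamma/\Gamma_{\delta_i}.$$
Let $\Sigma$ be the nerve of the cover $\{W_{i,g}\}$. The vertices of a simplex have distinct indices $i$. Hence $\dim\Sigma \leq n-1$, and the stabilizer of a simplex fixes its vertices. It is bounded because it lies in a conjugate of some $\Gamma_{\delta_i}$. A partition of unity with supports in the $W_i$ lifts to $\scrS$ and gives the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cd-thm}]
Let $c$ be the supremum in the statement, which we may assume to be finite. Let $M$ be an $R\Gamma$-module, and let $H^*_\Gamma(-; M)$ denote the cohomology of the Borel construction. Since $\scrS$ is contractible, the composition
$$H^i(\Gamma, M) \to H^i_\Gamma(\Sigma; M) \to H^i_\Gamma(\scrS; M)$$
is an isomorphism. There is a spectral sequence
$$E_1^{a,b} = \prod_\theta H^b(\Gamma_\theta, M) \ \Rightarrow\ H^{a+b}_\Gamma(\Sigma; M),$$
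where $\theta$ runs over representatives of the orbits of $a$-simplices \cite[Chapter VII]{Bro}. Its terms vanish unless $a \leq n-1$ and $b \leq c$. Hence $H^i(\Gamma, M) = 0$ for $i > n-1+c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank-cor}]
In assertion 1 all bounded subgroups are trivial. For assertion 2, the algebraic elements form a subgroup because $\deg(gh) \leq \deg g\deg h$. Lifts of $n$ independent elements of the quotient would generate a copy of $\zz^n$, contradicting assertion 1.
\end{proof}

\begin{example}
For $n \geq 2$, rank $n-2$ occurs on $\af^n$ in every characteristic. Choose distinct $a_1, \ldots, a_{n-2} \in \kk$. The ring $\kk[s, (s-a_1)^{-1}, \ldots, (s-a_{n-2})^{-1}]$ is free of rank $n-1$ over $\kk[t]$, where $t := s + \sum(s-a_i)^{-1}$. Multiplication by the units $s - a_i$ gives a copy of $\zz^{n-2}$ in $\GL_{n-1}(\kk[t]) \subseteq \Aut(\af^n)$. The powers of a non-constant unit are linearly independent over $\kk$, so their matrices have unbounded degree. We do not know whether rank $n-1$ occurs for $n \geq 3$.
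\end{example}

\subsection{Finite fields}

\begin{proof}[Proof of Theorem \ref{finite-thm}]
Take $\kk := \overline\ff_q$, $X := \af^n$ and $G := \Aut(\af^n_{\ff_q})$. Bounded subgroups of $G$ are finite, and algebraic elements of $\Aut(X)$ have finite order. So both upper bounds follow from Theorem \ref{cd-thm}. For $n \geq 2$ we now construct a subgroup $\Gamma$ of $G$ with $H_{n-1}(\Gamma, \qq) \neq 0$.

Let $\Aff \subseteq G$ be the affine group, and choose $e \geq 2$ with $q^{e+1} > n\lvert\Aff\rvert$. With indices taken modulo $n$, put
$$\Delta := \{\deg_w \in \scrS : w_i \leq e\,w_{i+1} \text{ for all } i\}.$$
In the coordinates $\log w_i$ this is an $(n-1)$-simplex, and we regard it as a singular simplex of $\scrS$. Its facet $w_i = e\,w_{i+1}$ is fixed pointwise by the group $U_i$ of order $q^{e+1}$ consisting of the substitutions $x_i \mapsto x_i + Q(x_{i+1})$ with $\deg Q \leq e$.

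Let $\Gamma$ be the kernel of the action of $G$ on the points of $\af^n$ over a finite extension of $\ff_q$. We take the extension so large that $\Aff$ and all the $U_i$ inject into the finite group $\bar G := G/\Gamma$. Since $\scrS$ is contractible and the stabilizers are finite, the singular complex $C_*(\scrS; \qq)$ is a projective resolution of $\qq$ over $\qq\Gamma$. So its coinvariants compute $H_*(\Gamma, \qq)$. For $c \in \qq^{\bar G}$ consider the chain
$$z_c := \sum_{g \in \bar G} c_g\,[g\Delta] \in C_{n-1}(\scrS; \qq)_\Gamma.$$
It is a cycle provided that
\begin{align}
\sum_{u \in U_i} c_{gu} = 0 \quad \text{for all } i \text{ and all } g \in \bar G. \label{cycle}
\end{align}
These are $n|\bar G|/q^{e+1}$ linear conditions.

We detect such cycles by maps to a sphere. Consider the open $(n-1)$-cell
$$O := \{\deg_w \in \scrS : w_1 > \cdots > w_n > w_1/2\}.$$
Its translates $sO$ by the permutations $s \in S_n \subseteq \Aff$ are disjoint and lie in the interior of $\Delta$. For $\delta = \deg_w \in O$, the space $F^\delta_{w_i}$ is spanned by $1, x_i, \ldots, x_n$. Hence all points of $O$ have the same stabilizer in $G$, namely the group $B$ of triangular affine maps. Moreover, two weighted degrees in one $G$-orbit have the same weights up to order, because their associated graded rings have the same Hilbert series $\prod(1 - T^{w_i})^{-1}$ (cf.\ \cite{LP}). It follows that for $g, h \in \bar G$, $\delta \in \Delta$ and $\delta' \in O$,
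\begin{align}
\pi(g\delta) = \pi(h\delta') \iff \delta = s\delta' \text{ and } g \in hBs^{-1} \text{ for some } s \in S_n. \label{overlap}
\end{align}

Let $Y := \bigcup_g \pi(g\Delta)$, a compact subset of $\scrS/\Gamma$. For $h \in \bar G$ define a map $\phi_h$ from $Y$ to the sphere $O \cup \{\infty\}$ by sending $\pi(h\delta')$ to $\delta'$ for $\delta' \in O$, and all other points to $\infty$. By \eqref{overlap} it is well defined and its pull-back to each copy of $\Delta$ is continuous. So $\phi_h$ is continuous. Since $\dim\scrS/\Gamma \leq n-1$, it extends to $\scrS/\Gamma$ by (D3). By \eqref{overlap} its degree on the image of a cycle $z_c$ is
$$\ell_h(c) := \sum_{b \in B}\sum_{s \in S_n}\sgn(s)\,c_{hbs^{-1}}.$$
In particular $z_c$ is not a boundary if some $\ell_h(c)$ is non-zero.

Since $B \cap S_n$ is trivial, the linear form $\ell_h$ is non-zero. It is supported on the coset $h\Aff$. So the forms $\ell_h$ span a space of dimension at least $|\bar G|/\lvert\Aff\rvert$, which exceeds the number of conditions \eqref{cycle}. Hence some solution $c$ of \eqref{cycle} has $\ell_h(c) \neq 0$ for some $h$. Therefore $H_{n-1}(\Gamma, \qq) \neq 0$, and $\cd_\qq G \geq \cd_\qq\Gamma \geq n-1$.
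\end{proof}

\begin{rem}
Consequently, in positive characteristic $\Aut(\af^n)$ cannot act with bounded stabilizers on any contractible CW complex of dimension less than $n-1$.
\end{rem}

\subsection{Finitely generated groups and lattices}

\begin{proof}[Proof of Theorem \ref{as-thm}]
Let $k_0$ be the prime field of $\kk$. The group $\Gamma$ is defined over a finitely generated $k_0$-subalgebra $R$ of $\kk$, which we may assume to be regular after inverting an element. Then $R$ is finite and projective over a polynomial ring $k_0[t_1, \ldots, t_s]$, hence free by the Quillen--Suslin theorem. Restriction of scalars embeds $\Gamma$ in $\Aut(\af^N_{k_0})$ for some $N$. Assertion 1 now follows from Theorem \ref{finite-thm}.

In assertion 2 the condition is clearly necessary. Assume that all free abelian subgroups of $\Gamma$ have rank $\leq r$. We have $\Gamma \subseteq \Aut(\af^N_{\zz[1/M]})$ for some $M$; let $S$ be the set of primes dividing $M$. By Bass and Lubotzky \cite{BL}, a finitely generated group of automorphisms of a variety in characteristic zero is virtually torsion-free. So we may assume that $\Gamma$ is torsion-free. By Theorem \ref{cd-thm} it suffices to bound $\cd H$ uniformly for the bounded subgroups $H$ of $\Gamma$. By Serre's theorem \cite[Chapter VIII]{Bro} we are free to replace $H$ by a subgroup of finite index.

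The $\qq$-span $W$ of the functions $h^*x_i$, $h \in H$, has finite dimension, and $H$ preserves the $\zz[1/M]$-lattice $W \cap \zz[1/M][x]$. So $H$ lies in an $S$-arithmetic subgroup of its Zariski closure $\mathbf H \subseteq \GL(W)$. We may assume that $\mathbf H$ is connected. Let $\mathbf U$ be its unipotent radical and $\mathbf L := \mathbf H/\mathbf U$.

Since $\mathbf H$ acts faithfully on $\af^N$, its tori have dimension $\leq N$. Hence the dimension of the reductive group $\mathbf L$ is bounded in terms of $N$. After passing to finite index, the image of $H$ lies in a torsion-free $S$-arithmetic subgroup of $\mathbf L(\qq)$. Such a group acts freely and properly on the product of a symmetric space and $|S|$ extended Bruhat--Tits buildings \cite{BS}. So this image has cohomological dimension at most $(1 + |S|)\dim\mathbf L$.

The kernel $H \cap \mathbf U$ is countable, torsion-free and nilpotent. In any finitely generated subgroup of it, a maximal abelian normal subgroup has rank $\leq r$ and is its own centralizer, so the quotient embeds in the unitriangular group of size $r$. The finitely generated subgroups therefore have Hirsch length at most $r(r+1)/2$, and $\cd(H \cap \mathbf U) \leq r(r+1)/2 + 1$. Since cohomological dimension is subadditive in extensions, we obtain a bound for $\cd H$ which is independent of $H$.
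\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice-thm}]
Let $\rho$ be the homomorphism. We may assume that $\Gamma$ is normal in $\SL_m(\zz)$, of index $N$. Let $E$ be any conjugate of an elementary matrix. We first show that $\rho(E^N)$ is algebraic.

The element $E$ generates the centre of a conjugate of the upper unitriangular group. Let $U$ be the intersection of this conjugate with $\Gamma$. Its centre consists of powers of $E$, and $\cd U = m(m-1)/2 > n-1$. By Corollary \ref{rank-cor} there is $u \neq 1$ in $U$ such that $\rho(u)$ is algebraic (possibly trivial). Let $Z_1 \subseteq Z_2 \subseteq \cdots$ be the upper central series of $U$, and let $j$ be minimal with $u \in Z_j$. There are $g_1, \ldots, g_{j-1} \in U$ such that the homomorphism
$$Z_j \to Z_1, \qquad x \mapsto [\ldots[[x, g_1], g_2], \ldots, g_{j-1}],$$
sends $u$ to an element $z \neq 1$. Each power $z^a$ is then a word of fixed length in $u^{\pm a}$ and the $g_i^{\pm 1}$. So $\rho(z)$ is algebraic. Since $z$ is a non-trivial power of $E$, the automorphism $\rho(E^N)$ is algebraic as well.

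By Carter and Keller \cite{CK}, there is $L$ such that every $\gamma \in \SL_m(\zz)$ is a product $E_1^{a_1} \cdots E_L^{a_L}$ of powers of elementary matrices. Write $a_i = Nb_i + r_i$ with $0 \leq r_i < N$, and move the factors $E_i^{r_i}$ to the right. We get
$$\gamma = (E'_1)^{Nb_1} \cdots (E'_L)^{Nb_L}\gamma_0,$$
where the $E'_i$ are conjugates of elementary matrices, and the $E'_i$ and $\gamma_0$ lie in a finite set independent of $\gamma$. If $\gamma \in \Gamma$, then $\gamma_0 \in \Gamma$. Each factor has an image of bounded degree, so $\rho(\Gamma)$ is bounded.
\end{proof}

\end{document}
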